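# Benjamini–Schramm continuity of the Tutte polynomial on the whole quadrant $x,y\ge1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Csikvári and Frenkel proved that the free energy of the Tutte polynomial $Z_G(q,v)$ converges along every Benjamini–Schramm convergent sequence of bounded degree, provided $q$ lies outside a set enclosing the roots. They asked how this condition can be relaxed. We prove convergence for all $q>0$ and $v\ge0$, including at phase transitions, and with a suitable normalization we need no degree bound. Consequently, the normalized logarithm of $T_G(x,y)$ is estimable for all $x,y\ge1$, and all fractional root moments converge. We also prove that every log-supermodular local model has an estimable free energy, and that random-cluster measures with $q\le1$ converge locally.

## 1. Introduction

Graphs $G=(V,E)$ are finite and simple, with $n=|V|$ and $m=|E|$. For $A\subseteq E$, let $k(A)$ be the number of components of $(V,A)$. The two forms of the Tutte polynomial are

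$$Z_G(q,v)=\sum_{A\subseteq E}q^{k(A)}v^{|A|},\qquad T_G(x,y)=\frac{Z_G\big((x-1)(y-1),\,y-1\big)}{(x-1)^{k(E)}(y-1)^{n}}. \tag{1}$$

A sequence $(G_i)$ is *BS convergent* if, for every $r$, the law of the rooted $r$-ball around a uniform vertex converges to a probability distribution on finite rooted graphs. A graph parameter is *estimable* if it converges along every BS convergent sequence of bounded degree.

### Previous results

Extending work of Abért and Hubai [1], Csikvári and Frenkel [12, Theorem 1.10] proved a convergence theorem for multiplicative graph polynomials of exponential type. For the Tutte polynomial it gives the following.

**Theorem CF.** *Fix $v\in\mathbb C$ and a BS convergent sequence $(G_i)$ of bounded degree. Let $\sigma_i$ be the uniform distribution on the roots of $Z_{G_i}(\cdot,v)$. These roots are uniformly bounded. Let $K$ be a compact set with connected complement that contains all of them. Then:*

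*(a) $\int g\,d\sigma_i$ converges for every continuous $g:K\to\mathbb R$ that is harmonic on $\operatorname{int}K$;*

*(b) $n_i^{-1}\log|Z_{G_i}(\xi,v)|$ converges for $\xi\notin K$.*

Their paper ends by asking how the condition $\xi\notin K$ can be relaxed. It points to Lyons's theorem on spanning trees, which the method does not reach. The best results I know are these.

* **Arbitrary limits.** Lyons [19] proved convergence of $n^{-1}\log T_G(1,1)$ for connected graphs of bounded average degree. Convergence is also known in high-temperature and zero-free regimes [1, 6, 12, 21]. The case $q=1$ is trivial, and for $q=2$ the special theory of the Ising ferromagnet is available; see [4, 13].
* **Tree limits.** Dembo, Montanari and Sun [14] treated the Potts model in uniqueness regimes.
* **$d$-regular graphs of large girth.** Dembo, Montanari, Sly and Sun [15] treated integer $q$ and even $d$. Bencs, Borbényi and Csikvári [4] treated all real $q\ge2$ with $v\ge0$, and also $x\ge d-1$ with $y\ge 0$. Bencs and Csikvári [5] treated $x\ge1$ with $0\le y\le1$. These papers also compute the limit. Even for these graphs, the summary in [4, Theorem 1.2] does not cover the range $0<q<2$, $1<x<d-1$.

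### New results

**Theorem 1.** *Let $(G_i)$ be any BS convergent sequence, with no assumption on the degrees.*

*(a) For all $q>0$ and $v\ge0$, the sequence $n_i^{-1}\big(\log Z_{G_i}(q,v)-m_i\log(1+v)\big)$ converges.*

*(b) If $m_i/n_i$ is bounded, then $n_i^{-1}\big(\log T_{G_i}(x,y)-m_i\log y\big)$ converges locally uniformly on $[1,\infty)^2$.*

*In particular, $n^{-1}\log Z_G(q,v)$ and $n^{-1}\log T_G(x,y)$ are estimable for all $q>0$, $v\ge0$ and $x,y\ge1$.*

The point $(1,1)$ is Lyons's convergence theorem. Theorem 1 also covers the number of forests $T_G(2,1)$, the number of connected spanning subgraphs $T_G(1,2)$, and the ferromagnetic Potts model at every temperature. The limit can have a first-order phase transition [4], so the theorem cannot follow from a zero-free region.

For $v\ge0$, both parts of Theorem CF improve.

**Theorem 2.** *In the setting of Theorem CF, suppose $v\ge0$. Then:*

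*(a) $\int g\,d\sigma_i$ converges for every continuous $g:K\to\mathbb R$ that is harmonic on $\operatorname{int}K\setminus[0,\infty)$, and $\int(-z)^s\,d\sigma_i(z)$ converges for every real $s>0$;*

*(b) $n_i^{-1}\log|Z_{G_i}(\xi,v)|$ converges for all $\xi\in(\mathbb C\setminus K)\cup(0,\infty)$.*

Part (b) fails for every $v\in(-1,0)$, as shown in Section 7. So this extension cannot hold for the whole class of polynomials in [12].

Theorem 1 rests on two further results. Their terminology is defined in Section 2.

**Theorem 3.** *For every supermodular local energy $H$, the parameter $n^{-1}\log\sum_A\exp H(A)$ is estimable.*

**Theorem 4.** *Let $0<q\le1$ and $v>0$, and let $\mu_G(A)=q^{k(A)}v^{|A|}/Z_G(q,v)$. For every local observable $F$, the parameter $n^{-1}\mathbb E_{\mu_G}F$ is estimable.*

**Sources of the methods.** Theorem 3 uses a concave variational principle that combines sequential sampling with the Lovász extension [18]. This principle, and its optimization by supergradient ascent, appear in Liu and Yin's subexponential algorithm for #BIS [17]. The new point here is that, when the sites are ordered at random, each exact ascent step is a local operation. Random orders are familiar from entropy theory; see [3].

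Theorem 4 combines the log-concavity theorem of Brändén and Huh [7], an entropy dissipation argument in the style of Holley [16], and a bound on contacts between large clusters (Lemma 8).

## 2. Locality and truncation

In Sections 2–4, all degrees are at most a fixed $\Delta$. We use repeatedly that a uniform limit of estimable parameters is estimable.

The set $\mathcal S$ of *sites* of $G$ is either $E$ or $V$. In Theorem 3, vertices may also carry colours from a fixed finite set. Isomorphisms and BS convergence then respect the colours.

A quantity attached to a vertex or edge may depend on $G$ and on data carried by the sites. It is *local* if, for some $r$ independent of $G$, it is determined by the isomorphism type of the rooted $r$-neighbourhood together with the data there. Composing local rules preserves locality, and so does integrating out i.i.d. data. If $a_e$ is local and involves no data, then $n^{-1}\sum_ea_e$ is estimable.

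For $H:2^{\mathcal S}\to\mathbb R$, write $\partial_eH(A)=H(A\cup\{e\})-H(A\setminus\{e\})$.

* A *local energy* is a family $H=H_G$ such that $\partial_eH(A)$ is local and $H(\emptyset)/n$ is estimable. There are finitely many neighbourhood types, so $|\partial_eH|\le B$ for some constant $B$.
* $H$ is *supermodular* if each $\partial_eH(A)$ is nondecreasing in $A$.
* A *local observable* is a sum $F(A)=\sum_{u\in V}F_u(A)$ in which $F_u(A)$ is local. Its increments are local and uniformly bounded.

We write $A+e$ and $A-e$ for adding and removing an element, and $\mathrm{KL}$ for relative entropy. We will use the Gibbs inequality

$$\mathbb E_\nu F\le \mathrm{KL}(\nu\|\mu)+\log\mathbb E_\mu\exp F. \tag{2}$$

The function $k$ is not a local observable, so we truncate it. For an integer $L\ge1$, put

$$\varphi(s)=\max(0,1-s/L),\qquad k_L(A)=\sum_{C}\varphi(|C|),$$

where $C$ runs over the vertex sets of the components of $(V,A)$. Let $d_e=-\partial_ek\in\{0,1\}$ and $d_e^L=-\partial_ek_L$.

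**Lemma 5.** *The function $k_L$ is a supermodular local observable, and $0\le k-k_L\le n/L$. Let $e\notin A$. If the ends of $e$ are connected in $A$, then $d_e(A)=d^L_e(A)=0$. If they lie in distinct components of sizes $s\le t$, then*

$$0\le d_e(A)-d_e^L(A)\le\min(1,s/L).$$

*Proof.* Let $C_u(A)$ be the component of $u$. Then $k_L=\sum_u\varphi(|C_u|)/|C_u|$, and each term is determined within distance $L$ of $u$. The bound on $k-k_L$ follows from $0\le1-\varphi(s)\le s/L$.

If the ends of $e$ are connected, adding $e$ changes no component. Otherwise $d_e=1$ and $d_e^L=\varphi(s)+\varphi(t)-\varphi(s+t)$. Since $\varphi$ is convex and nonincreasing, this expression is nonincreasing in $s$ and $t$, and it lies in $[\varphi(s),1]$. This proves the displayed inequality. It also shows that $d_e^L(A)$ is nonincreasing in $A$, which is supermodularity. ∎

## 3. Supermodular energies: proof of Theorem 3

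We may assume $H(\emptyset)=0$. Put $N=|\mathcal S|$ and $Z=\sum_A\exp H(A)$, and let $h(p)=-p\log p-(1-p)\log(1-p)$. Fix an integer $M\ge2$ and put $B'=B+1+\log M$. We will approximate $\log Z$ within $2NB'/M$ by a sum of local terms.

**Step 1: sequential sampling.** Give each site two independent labels $\tau_e,U_e$, uniform on $(0,1)$. Let $\mathcal F_e$ be generated by all the $\tau_f$ and all the variables $U_f\mathbf 1\{\tau_f<\tau_e\}$. Then $U_e$ is independent of $\mathcal F_e$.

A *control* is a family $p=(p_e)$ in which $p_e\in[0,1]$ is $\mathcal F_e$-measurable. Define

$$X(p)=\{e:U_e\le p_e\},\qquad \Phi(p)=\mathbb E\Big[H(X(p))+\sum_eh(p_e)\Big].$$

We claim that

$$\log Z=\max_p\Phi(p). \tag{3}$$

Condition on $\tau$, and list the sites by increasing $\tau_e$. The decisions made before $e$ are functions of the earlier $U_f$. Hence the entropy of the decision at $e$, given the earlier decisions, is at least its entropy given the earlier $U_f$. The latter is $\mathbb E[h(p_e)\mid\tau]$. By the chain rule, the entropy of $X(p)$ is at least $\sum_e\mathbb E[h(p_e)\mid\tau]$. Now (2), with uniform $\mu$, gives $\Phi(p)\le\log Z$.

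Equality holds for the control $p^*$ in which $p_e^*$ is the conditional probability, under the measure $\exp(H)/Z$, of including $e$ given the earlier decisions. This proves (3).

**Step 2: a concave relaxation.** For $z\in[0,1]^{\mathcal S}$, the Lovász extension is

$$\widehat H(z)=\int_0^1H(\{e:z_e>\theta\})\,d\theta.$$

List the sites by nonincreasing $z_e$, breaking ties by $\tau$, and put

$$g_e(z)=\partial_eH(\{f:f\text{ is listed before }e\}).$$

Supermodularity gives $H(A)\le\sum_{e\in A}g_e(z)$, with equality when $A$ is an initial segment of the list. Integrating over level sets gives

$$\widehat H(z')\le\sum_eg_e(z)z'_e,\quad\text{with equality for }z'=z. \tag{4}$$

Moreover, $|g_e|\le B$, and $g_e$ is a local function of $(z,\tau)$.

Consider arrays $y=(y_{e,j})_{e\in\mathcal S,\,1\le j\le M}$ with $y_{e,j}\in L^2(\mathcal F_e)$, and give them the inner product

$$\langle y,y'\rangle=\frac1M\sum_{e,j}\mathbb E[y_{e,j}y'_{e,j}].$$

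Call $y$ *feasible* if each vector $y_e$ takes its values in the polytope $P=\{1\ge a_1\ge\dots\ge a_M\ge0\}$. Put

$$j_e=\lceil MU_e\rceil,\qquad z_e(y)=y_{e,j_e},\qquad s_j=h(j/M)-h((j-1)/M).$$

For feasible $y$, define

$$Q(y)=\mathbb E\,\widehat H(z(y))+\sum_{e,j}s_j\,\mathbb E\,y_{e,j}.$$

For $\theta\in(0,1)$, the formula $p^\theta_e=\#\{j:y_{e,j}>\theta\}/M$ defines a control. It satisfies $X(p^\theta)=\{e:z_e(y)>\theta\}$ and $h(p_e^\theta)=\sum_js_j\mathbf 1\{y_{e,j}>\theta\}$. Therefore

$$Q(y)=\int_0^1\Phi(p^\theta)\,d\theta\le\log Z. \tag{5}$$

Concavity and symmetry of $h$ give

$$|h(a)-h(b)|\le h(1/M)\le(1+\log M)/M\quad\text{whenever }|a-b|\le1/M. \tag{6}$$

Let $y^*_{e,j}=\mathbf 1\{p^*_e\ge j/M\}$, so that $Q(y^*)=\Phi(\lfloor Mp^*\rfloor/M)$. Rounding the random variables $p_e^*$ changes the membership of each site in $X(p^*)$ with probability at most $1/M$. With (3) and (6), this gives

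$$Q(y^*)\ge\log Z-NB'/M. \tag{7}$$

**Step 3: supergradient ascent.** For feasible $y$, define

$$\Gamma(y)_{e,j}=M\,\mathbb E\big[g_e(z(y))\mathbf 1\{j_e=j\}\,\big|\,\mathcal F_e\big]+Ms_j.$$

Since $\mathbb P(j_e=j\mid\mathcal F_e)=1/M$, we have $|\Gamma(y)_{e,j}|\le B'$. By (4), every feasible $y'$ satisfies

$$Q(y')\le\langle\Gamma(y),y'\rangle,\quad\text{with equality for }y'=y. \tag{8}$$

Set $\eta=1/(B'M)$ and $y^0=0$. Obtain $y^{t+1}$ from $y^t+\eta\Gamma(y^t)$ by Euclidean projection onto $P$, separately for each site and each outcome of the labels. The result is feasible, and the projection does not increase the distance to $y^*$. So (8) gives

$$\|y^{t+1}-y^*\|^2\le\|y^t-y^*\|^2-2\eta\big(Q(y^*)-Q(y^t)\big)+\eta^2NB'^2.$$

Sum over $0\le t<M^2$ and use $\|y^*\|^2\le N$. The average of $Q(y^*)-Q(y^t)$ is then at most $NB'/M$. With (5) and (7), we obtain

$$0\le\log Z-\frac1{M^2}\sum_{t<M^2}Q(y^t)\le\frac{2NB'}{M}. \tag{9}$$

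**Step 4: the iterates are local.** Suppose that $y^t_e$ is a local function of the labels, as it is for $t=0$. Then so are $z_e(y^t)$ and $g_e(z(y^t))$. Conditional expectation given $\mathcal F_e$ integrates out the variables $U_f$ with $\tau_f\ge\tau_e$. These variables are independent, so a local function of the labels stays local. Hence $\Gamma(y^t)_e$ and $y_e^{t+1}$ are local.

It follows that $Q(y^t)=\langle\Gamma(y^t),y^t\rangle$ is a sum, over the sites, of local quantities involving no data. So $Q(y^t)/n$ is estimable. Since $N/n$ is bounded, letting $M\to\infty$ in (9) proves Theorem 3. ∎

## 4. The case $q\le1$: proof of Theorem 4

Fix $0<q\le1$ and $v>0$, and put $\Lambda=v/q$ and $\mu=\mu_G$. In this section $C$ denotes constants that depend only on $\Delta,q,v$. The symbol $\sum_{A,e}$ denotes a sum over $A\subseteq E$ and $e\in E\setminus A$. Put

$$c_e(A)=\frac{\mu(A+e)}{\mu(A)}=vq^{-d_e(A)},\qquad \psi(a,b)=a\log\frac ab-a+b.$$

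The function $\psi$ is nonnegative, jointly convex and homogeneous of degree one.

We will approximate $\mu$ by running a truncated Markov chain for a bounded time.

### 4.1 Entropy inequalities

We use the following theorem of Brändén and Huh.

> For every matroid with rank function $\operatorname{rk}$ and every $0<q\le1$, the polynomial $\sum_Rq^{-\operatorname{rk}(R)}\prod_{e\in R}x_e$ is log-concave on the positive orthant.

Indeed, its homogenization is Lorentzian [7, Theorem 4.10], and Lorentzian polynomials are log-concave there [7, Theorem 2.30].

The next lemma is a modified log-Sobolev inequality. Its proof follows the entropy contraction method of [2, 10, 11].

**Lemma 6.** *Every strictly positive probability measure $\nu$ on $2^E$ satisfies*

$$\mathrm{KL}(\nu\|\mu)\le\sum_{A,e}\psi\big(\nu(A+e),\,c_e(A)\nu(A)\big).$$

*Proof.* Sample $A$ from $\nu$, and form $S\subseteq A$ by keeping each element independently with probability $t$. Let $\nu_t$ be the law of $S$, and define $\mu_t$ in the same way. Put $f_t=\nu_t/\mu_t$ and $D(t)=\mathrm{KL}(\nu_t\|\mu_t)$. The function $D$ is smooth on $(0,1]$. Also $D(0+)=0$, because both laws concentrate on $\emptyset$ and $f_t$ stays between $\min\nu/\mu$ and $\max\nu/\mu$.

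Differentiating $\nu_t(S)=t^{|S|}\sum_{A\supseteq S}\nu(A)(1-t)^{|A\setminus S|}$ gives

$$t\,\nu_t'(S)=|S|\nu_t(S)-\sum_{e\notin S}\nu_t(S+e),$$

and likewise for $\mu_t$. Since $D'=\sum_S(\nu_t'\log f_t-\mu_t'f_t)$, it follows that

$$\begin{aligned}tD'(t)&=\sum_{S,e}\Big[\nu_t(S+e)\log\frac{f_t(S+e)}{f_t(S)}-\mu_t(S+e)\big(f_t(S+e)-f_t(S)\big)\Big]\\&=\sum_{S,e}\nu_t(S)\,\psi\Big(\frac{\nu_t(S+e)}{\nu_t(S)},\frac{\mu_t(S+e)}{\mu_t(S)}\Big).\end{aligned}\tag{10}$$

Thus the lemma asserts that $D(1)\le D'(1)$.

Fix $0<t<1$. Let $\nu^S$ and $\mu^S$ be the two conditional laws of $R=A\setminus S$ given $S$. For $e\notin S$, they give the event $e\in R$ the probabilities

$$a_e=\frac{1-t}{t}\,\frac{\nu_t(S+e)}{\nu_t(S)},\qquad b_e=\frac{1-t}{t}\,\frac{\mu_t(S+e)}{\mu_t(S)}.$$

We have $\mu^S(R)\propto q^{-\operatorname{rk}(R)}((1-t)v)^{|R|}$, where $\operatorname{rk}(R)=k(S)-k(S\cup R)$ is the rank in the graphic matroid with $S$ contracted. So the generating polynomial of $\mu^S$ is log-concave. Bounding its logarithm by the tangent plane at $(1,\dots,1)$ gives

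$$\log\mathbb E_{\mu^S}\prod_{e\in R}x_e\le\sum_{e\notin S}b_e(x_e-1).$$

Apply (2) to $F(R)=\sum_{e\in R}\log x_e$ with $x_e=a_e/b_e$. This gives $\mathrm{KL}(\nu^S\|\mu^S)\ge\sum_{e\notin S}\psi(a_e,b_e)$.

The two joint laws of $(A,S)$ have relative entropy $D(1)$. By the chain rule and (10),

$$D(1)-D(t)=\sum_S\nu_t(S)\,\mathrm{KL}(\nu^S\|\mu^S)\ge(1-t)D'(t).$$

Hence $(D(1)-D(t))/(1-t)$ is nondecreasing. Its limits at $0$ and $1$ are $D(1)$ and $D'(1)$. ∎

**Lemma 7.** *Suppose $|\partial_eF|\le1$ for all $e$. For every probability measure $\nu$ and every $0<\theta\le1$,*

$$|\mathbb E_\nu F-\mathbb E_\mu F|\le\theta^{-1}\mathrm{KL}(\nu\|\mu)+\theta m.$$

*Proof.* This is Herbst's argument. Let $\Psi(\theta)=\log\mathbb E_\mu\exp(\theta F)$, and apply Lemma 6 to the measure $\mu\exp(\theta F-\Psi(\theta))$. For $|z|\le1$ we have $\psi(a,a\exp(-z))=a(z-1+\exp(-z))\le az^2$. Taking $z=\theta\,\partial_eF(A)$ gives

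$$\theta\Psi'(\theta)-\Psi(\theta)\le\theta^2m.$$

So $(\Psi(\theta)/\theta)'\le m$, and hence $\Psi(\theta)\le\theta\,\mathbb E_\mu F+\theta^2m$. Now apply (2) to $\theta F$, and repeat the argument with $-F$. ∎

### 4.2 Distinct large clusters rarely touch

Let $P_\ell(A)$ be the number of edges $e\notin A$ that join two distinct components of $(V,A)$, each with at least $\ell$ vertices. By Lemma 5, these are the only edges at which $d_e-d_e^L$ can exceed $\ell/L$.

The next lemma shows that such edges are rare under any measure that approximately tolerates inserting and deleting one edge. It is in the spirit of Burton and Keane [8], but it holds on every finite graph of bounded degree.

**Lemma 8.** *Let $0\le\delta\le1$. Suppose that a probability measure $\nu$ and numbers $\gamma_e(A)\in[v,\Lambda]$ satisfy*

$$\sum_{A,e}|\nu(A+e)-\gamma_e(A)\nu(A)|\le\delta n. \tag{11}$$

*Then, for all integers $J\ge2$ and $\ell\ge1$,*

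$$\mathbb E_\nu P_\ell\le Cn\Big(\frac J\ell+\frac1{\sqrt{\log J}}+\sqrt\delta\Big).$$

*Proof.* Call $e\in A$ an *$\ell$-bridge* if deleting it splits its component into two parts, each with at least $\ell$ vertices. Let $b(A)$ be the number of $\ell$-bridges. An edge $e\notin A$ is counted by $P_\ell(A)$ exactly when it is an $\ell$-bridge of $A+e$. So (11) gives

$$v\,\mathbb E_\nu P_\ell\le\mathbb E_\nu b+\delta n. \tag{12}$$

We bound $b$ by estimating a weighted count in two ways.

*Upper bound.* For a vertex $u$, put

$$W_u(A)=\sum_{f}\frac1{|C_u(A-f)|},$$

where $f$ runs over all bridges of the component of $u$ in $(V,A)$. Each bridge contributes exactly $2$ to $\sum_uW_u(A)$, one from each side. There are fewer than $n$ bridges, so $\sum_uW_u(A)\le2n$.

Let $\kappa=1+\frac12+\dots+\frac1J$. For an edge $e=uu'$, put

$$w_e(A)=\min\{\kappa,\ W_u(A)+W_{u'}(A)\}.$$

Then $\sum_ew_e(A)\le2\Delta n$, and (11) gives

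$$\mathbb E_\nu\sum_{e\in A}w_e(A-e)=\sum_{A,e}\nu(A+e)w_e(A)\le2\Lambda\Delta n+\kappa\delta n. \tag{13}$$

*Lower bound.* Fix $A$. Delete its $\ell$-bridges and regard each remaining component as a node. The $\ell$-bridges form a forest on these nodes. A node of degree one is a side of an $\ell$-bridge, so there are at most $n/\ell$ such nodes. Consequently, the edges of the forest can be partitioned into at most $2n/\ell$ paths whose inner nodes have degree two. Orient each path.

For $1\le j\le J$, consider the pairs $(e,f)$ of edges on the same path such that $f$ comes $j$ steps after $e$. Each path has at most $j$ edges that begin no such pair. So the number $N_j$ of pairs satisfies

$$N_j\ge\big(b(A)-2Jn/\ell\big)_+.$$

Let $s(e,f)\ge j$ be the total number of vertices in the $j$ nodes between $e$ and $f$. Each node lies between at most $j$ of these pairs. Hence $\sum s(e,f)\le jn$, and Cauchy–Schwarz gives

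$$\sum\frac1{s(e,f)}\ge\frac{N_j^2}{jn},$$

where both sums run over the pairs at distance $j$.

The vertices between $e$ and $f$ form the component $C_u(A-e-f)$, where $u$ is the forward end of $e$. So $1/s(e,f)$ is the term of $W_u(A-e)$ indexed by $f$. For fixed $e$, these terms for $1\le j\le J$ sum to at most $\kappa$, and hence to at most $w_e(A-e)$. Therefore

$$\sum_{e\in A}w_e(A-e)\ge\frac\kappa n\big(b(A)-2Jn/\ell\big)_+^2.$$

Comparing with (13) gives $\mathbb E_\nu(b/n-2J/\ell)_+^2\le2\Lambda\Delta/\kappa+\delta$. Since $\kappa\ge\log J$, the lemma follows from Jensen's inequality and (12). ∎

### 4.3 A local approximation of $\mu$

**Lemma 9.** *For every $\varepsilon>0$ there are probability measures $\nu_G$ such that $\mathrm{KL}(\nu_G\|\mu_G)\le\varepsilon n$ for all $G$, and $n^{-1}\mathbb E_{\nu_G}F$ is estimable for every local observable $F$.*

*Proof.* Put $c_e^L(A)=vq^{-d_e^L(A)}$. Lemma 5 and $q\le1$ give

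$$v\le c_e^L\le c_e\le\Lambda,\qquad \sum_{e\notin A}\big(c_e(A)-c^L_e(A)\big)\le C\Big(\frac{\ell n}{L}+P_\ell(A)\Big). \tag{14}$$

Consider the continuous-time Markov chain in which each $e\in A$ is removed at rate $1$ and each $e\notin A$ is added at rate $c^L_e(A)$. It is reversible with respect to $\pi(A)\propto q^{k_L(A)}v^{|A|}$. Start it from the uniform distribution, and let $\rho_t$ be its law at time $t$. Define the strictly positive measure

$$\nu=\nu_G=\frac1{t_0}\int_0^{t_0}\rho_t\,dt.$$

The parameters $L$ and $t_0$ will be chosen independently of $G$.

*The entropy bound.* Put $\chi(a,b)=(a-b)\log(a/b)=\psi(a,b)+\psi(b,a)$. The forward equation and reversibility give

$$-\frac d{dt}\mathrm{KL}(\rho_t\|\pi)=I(\rho_t),\qquad\text{where}\quad I(\rho)=\sum_{A,e}\chi\big(\rho(A+e),\,c_e^L(A)\rho(A)\big).$$

We have $\mathrm{KL}(\rho_0\|\pi)\le\log(\max\pi/\min\pi)\le Cn$. This constant does not depend on $L$, because $0\le k_L\le n$. Since $I$ is convex,

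$$I(\nu)\le Cn/t_0.$$

Now $\chi(a,b)\ge(a-b)^2/(a+b)$, and $\sum_{A,e}\big(\nu(A+e)+c_e^L(A)\nu(A)\big)\le(1+\Lambda)m$. By Cauchy–Schwarz, $\nu$ satisfies (11) with $\gamma=c^L$ and $\delta=Ct_0^{-1/2}$.

For $b'\ge b$ we have $\psi(a,b')\le\psi(a,b)+b'-b\le\chi(a,b)+b'-b$. Hence, for large $t_0$, Lemma 6, (14) and Lemma 8 give

$$\begin{aligned}\mathrm{KL}(\nu\|\mu)&\le I(\nu)+\mathbb E_\nu\sum_{e\notin A}\big(c_e(A)-c_e^L(A)\big)\\&\le Cn\Big(t_0^{-1/4}+\frac\ell L+\frac J\ell+\frac1{\sqrt{\log J}}\Big).\end{aligned}$$

Take $\ell=J^2$, $L=J^3$ and $t_0=J$. For large $J$, the bound is at most $\varepsilon n$.

*Estimability.* Realize the chain by independent Poisson clocks of rate $1+\Lambda$ on the edges, with an independent uniform variable at each ring to decide the update. An update at $e$ reads at most $D$ edges, including $e$, all within distance $r$ of $e$. Here $D$ and $r$ depend only on $L$ and $\Delta$.

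Trace the state of $e$ backwards in time. A dependency chain is a sequence of rings at decreasing times in $[0,t_0]$, the first at $e$ and each later one at an edge read by its predecessor. The expected number of chains of length $j$ is at most

$$\frac{(D(1+\Lambda)t_0)^j}{j!},$$

which tends to $0$ as $j\to\infty$, uniformly in $G$. If there is no such chain, the trajectory of $e$ on $[0,t_0]$ is determined by the graph and the random data within distance $j(r+1)$ of $e$.

Thus $\mathbb E_{\nu_G}F_u$ is a uniform limit of local quantities involving no data. Hence $n^{-1}\mathbb E_{\nu_G}F$ is estimable. ∎

**Proof of Theorem 4.** Rescale $F$ so that $|\partial_eF|\le1$. Lemma 7 and Lemma 9, with $\varepsilon=\theta^2$, show that $n^{-1}\mathbb E_{\mu_G}F$ is within $\theta(1+\Delta)$ of an estimable parameter. Let $\theta\to0$. ∎

## 5. Proof of Theorem 1

**Bounded degree.** The case $v=0$ is trivial, so let $v>0$. Note that $m/n$ is estimable.

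Suppose $q\ge1$. By Lemma 5, $H(A)=k_L(A)\log q+|A|\log v$ is a supermodular local energy, and

$$\Big|\log Z_G(q,v)-\log\sum_A\exp H(A)\Big|\le\frac{n\log q}{L}.$$

Apply Theorem 3 and let $L\to\infty$. This shows that $n^{-1}\log Z_G(q,v)$ is estimable.

Suppose $q<1$, and let $\mathbb E_a$ denote expectation under the random-cluster measure with parameters $(a,v)$. Then

$$\frac1n\log Z_G(q,v)=\frac mn\log(1+v)-\int_q^1\frac{\mathbb E_a k}{n}\,\frac{da}a.$$

By Theorem 4, $\mathbb E_ak_L/n$ is estimable. By Lemma 5, so is $\mathbb E_ak/n\in[0,1]$. Dominated convergence completes this case.

**Arbitrary degrees.** Let $A$ contain each edge independently with probability $v/(1+v)$. The quantity in part (a) equals

$$\phi(G)=n^{-1}\log\mathbb E\,q^{k(A)}.$$

Form $G^\Delta$ by deleting every edge that has an end of degree greater than $\Delta$. Let $Y$ be the set of ends of the deleted edges. Adding edges inside $Y$ lowers the number of components by at most $|Y|$. Therefore

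$$|\phi(G)-\phi(G^\Delta)|\le|\log q|\cdot|Y|/n.$$

The $r$-ball of a vertex in $G^\Delta$ is determined by its $(r+1)$-ball in $G$. So $(G_i^\Delta)$ is BS convergent with bounded degree, and $\phi(G_i^\Delta)$ converges.

A vertex lies in $Y$ only if it or one of its neighbours has degree greater than $\Delta$. The laws of the $2$-balls are tight, so $\limsup_i|Y_i|/n_i\to0$ as $\Delta\to\infty$. Hence $\phi(G_i)$ is a Cauchy sequence. This proves (a).

**The closed quadrant.** The ratio $k(E(G_i))/n_i$ converges, since it is within $1/L$ of $k_L(E(G_i))/n_i$, which is the average of a bounded function of the $L$-ball. So (a) and (1) give the convergence in (b) for $x,y>1$.

The polynomial $T_G$ has nonnegative coefficients, degree at most $n$ in $x$, and degree at most $m$ in $y$. Hence $n^{-1}(\log T_G(x,y)-m\log y)$ is $1$-Lipschitz in $\log x$ and $(m/n)$-Lipschitz in $\log y$. When $m_i/n_i$ is bounded, these functions are equicontinuous. Convergence on $(1,\infty)^2$ therefore implies locally uniform convergence on $[1,\infty)^2$. ∎

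## 6. Proof of Theorem 2

Part (b) follows from Theorem CF and Theorem 1.

For part (a), note that $Z_{G_i}(\cdot,v)$ is monic of degree $n_i$ and has nonnegative coefficients. So $\sigma_i$ is invariant under conjugation and has no mass on $(0,\infty)$. Choose $R>0$ so that all roots satisfy $|z|\le R$. We use principal branches throughout.

**Fractional moments.** Integer moments converge by Theorem CF. Let $j<s<j+1$, where $j\ge0$ is an integer. For $z\notin(0,\infty)$,

$$\int_0^\infty\Big[\log\Big(1-\frac zq\Big)+\sum_{l=1}^j\frac{z^l}{lq^l}\Big]q^{s-1}\,dq=\frac{\pi\,(-z)^s}{s\sin\pi s}. \tag{15}$$

For $z<0$, substitute $u=-z/q$ and integrate by parts. This reduces (15) to Euler's integral $\int_0^\infty u^{j-s}(1+u)^{-1}du=\pi/\sin\pi(s-j)$. The identity extends to $\mathbb C\setminus[0,\infty)$ by analytic continuation, and it is trivial at $z=0$.

Average (15) over $\sigma_i$. The bracket becomes

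$$\beta_i(q)=\frac{\log Z_{G_i}(q,v)}{n_i}-\log q+\sum_{l=1}^j\frac1{lq^l}\int z^l\,d\sigma_i.$$

By Theorem 1, this converges for every $q>0$. We also have two bounds that are uniform in $i$.

* For $q\le2R$, the inequalities $q^{n_i}\le Z_{G_i}(q,v)\le(q+R)^{n_i}$ give $\beta_i(q)=O(q^{-j}+|\log q|)$.
* For $q\ge2R$, the Taylor series of the logarithm gives $\beta_i(q)=O(q^{-j-1})$.

Both bounds are integrable against $q^{s-1}\,dq$ on their ranges. By dominated convergence, $\int(-z)^s\,d\sigma_i$ converges.

**General test functions.** Put

$$\widetilde K=\{w:\operatorname{Re}w\ge0,\ -w^2\in K\}.$$

The map $w\mapsto-w^2$ sends the open right half-plane conformally onto $\mathbb C\setminus[0,\infty)$. So $g(-w^2)$ is continuous on the compact set $\widetilde K$ and harmonic on its interior.

The complement of $\widetilde K$ is connected. Indeed, any point of $\mathbb C\setminus K$ can be joined to $[0,\infty)$ by a path in $\mathbb C\setminus K$. Stopped when it first meets $[0,\infty)$, this path lifts to a path outside $\widetilde K$ that ends on the imaginary axis. The lifted path can then be continued into the open left half-plane, which is connected and disjoint from $\widetilde K$.

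Walsh's theorem [9, Lemma 3] states that on a compact set with connected complement, every continuous real function that is harmonic on the interior is a uniform limit of real parts of polynomials. Apply it on $\widetilde K$. Then, uniformly on all the roots, $g(z)$ is a limit of real parts of polynomials in $(-z)^{1/2}$. The integral of each such polynomial converges by the first part of the proof. Hence $\int g\,d\sigma_i$ converges. ∎

## 7. Sharpness and a further consequence

**Proposition 10.** *For every $v\in(-1,0)$, the parameter $n^{-1}\log Z_G(2,v)$ is not estimable.*

*Proof.* This is the standard maximum-cut obstruction. We have $Z_G(2,v)=\sum_{\omega}(1+v)^{a(\omega)}$, where $\omega$ runs over $\{\pm1\}^V$ and $a(\omega)$ counts the monochromatic edges.

For arbitrarily large $d$, there are $d$-regular graphs $G_i$ with girth tending to infinity and least adjacency eigenvalue at least $-2\sqrt{d-1}$ [20]. In these graphs, $a(\omega)\ge n_i(d-2\sqrt{d-1})/4$ for every $\omega$. If $d$ is large enough, this gives $Z_{G_i}(2,v)\le2^{-n_i}$.

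The bipartite double covers of the $G_i$ have $Z(2,v)\ge1$. Both sequences converge to the $d$-regular tree, so interleaving them gives the required example. ∎

Theorem 3 also applies to the independence polynomial $\operatorname{Ind}(G,\lambda)=\sum_{U\text{ independent}}\lambda^{|U|}$. For regular bipartite graphs of large girth, the following is due to Sly and Sun [22].

**Corollary 11.** *For every $\lambda>0$, the sequence $n_i^{-1}\log\operatorname{Ind}(G_i,\lambda)$ converges along every BS convergent sequence of bipartite graphs of bounded degree.*

*Proof.* Let $G_i'$ consist of two copies of $G_i$ with opposite proper $2$-colourings, and let $V_1,V_2$ be its colour classes. The colour of a uniform root is independent of its uncoloured ball, and it determines the colouring of that ball. So $(G_i')$ converges as a sequence of coloured graphs.

Take the vertices as sites, let $N(\cdot)$ denote the neighbourhood of a set, and put

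$$H(A)=|A\cap V_1|\log\lambda+|V_2\setminus N(A\cap V_1)|\log(1+\lambda).$$

This is a supermodular local energy, and $\sum_A\exp H(A)=2^{n_i}\operatorname{Ind}(G_i,\lambda)^2$. Apply Theorem 3. ∎

The proofs above do not cover negative $q$. In particular, they do not decide whether the normalized logarithm of the number of acyclic orientations, $n^{-1}\log T_G(2,0)$, is estimable.
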